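# Generic loss of regularity for the three-dimensional Euler equations on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s>7/2$. We prove that for a dense $G_\delta$ set of divergence-free data in $H^s(\mathbb T^3)$, the solution of the incompressible Euler equations becomes unbounded in $H^s$, in finite or infinite time. This establishes the three-dimensional form of Yudovich's loss-of-smoothness conjecture in these spaces. In particular, no steady flow on $\mathbb T^3$ is Lyapunov stable in $H^s$.

## 1. Introduction

Consider
$$\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0\qquad\text{on }\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3 .$$
Let $H^s_\sigma$ be the space of real divergence-free $H^s$ fields. We use the following classical facts, valid for $s>5/2$ [EM, BKM]. Each $u_0\in H^s_\sigma$ has a unique maximal solution $u\in C([0,T^*);H^s_\sigma)$, which is unbounded in $H^s$ if $T^*<\infty$. For $t<T^*$, the time-$t$ solution map is defined and continuous near $u_0$. Smooth data give solutions that are smooth on $[0,T^*)$.

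**Theorem.** *Let $s>7/2$ be real. The set of $u_0\in H^s_\sigma(\mathbb T^3)$ whose solution satisfies*
$$\sup_{0\le t<T^*}\|u(t)\|_{H^s}=+\infty$$
*is a dense $G_\delta$ subset of $H^s_\sigma(\mathbb T^3)$.*

Thus every flow, steady or not, loses regularity after some arbitrarily small perturbation. The data of global bounded solutions form a meagre set.

### Previous results

Yudovich conjectured that a substantial set of ideal flows lose smoothness, a set dense enough to contain small perturbations of every steady flow [Yu, MSY, DE]. In two dimensions, Koch [Ko] showed that Lagrangian stretching implies instability. Alazard and Said [AS] then proved generic unboundedness on $\mathbb T^2$ and $\mathbb R^2$.

In three dimensions, the known results are of three kinds.

* **Special solutions.** Infinite-time growth occurs for shear flows [Yu] and for antiparallel axisymmetric flows [CJ]. Finite-time blow-up was proved by Elgindi for $C^{1,\alpha}$ data [El] and by Chen and Hou with a boundary [CH]. Recent constructions give blow-up from smooth data on $\mathbb R^3$ (OpenAI; see the exposition [Zh]) and on $\mathbb T^3$ (Alpöge, Buckmaster and Coiculescu [ABC]). These theorems do not assert density.
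* **Instability of particular flows**, or of flows satisfying a spectral or stretching hypothesis [FV, LH, FSV, AO, Da].
* **Ill-posedness** in spaces without a local theory, such as $H^{5/2}$ [BL].

To my knowledge, density of unbounded solutions on $\mathbb T^3$ was not known in any space where the equations are well posed.

The theorem does not decide between finite and infinite time; density of finite-time blow-up is a stronger conjecture [Kl]. It gives no growth rate, and the proof does not cover $5/2<s\le7/2$.

### Method

We follow the scheme of [AS], which builds on Koch's argument and on Hani's use of Baire's theorem [Ha]. A uniform bound on a ball of data bounds the Lagrangian deformation, and virial identities combined with periodicity then give a contradiction.

The virial of [AS] on $\mathbb T^2$ uses the real-valued polar angle of the deformation, which has no three-dimensional counterpart. We obtain the contradiction from the vortex lines instead.

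1. The dilation observable of [AS], which goes back to Shankar, is applied in the tangent space of a particle. It shows that the quadratic part of the motion averages to zero (§2).
2. We can then follow waves of wavelength $\delta$ for times of order $1/\delta$. They obey a one-dimensional system along each vortex line (§3).
3. A rotation virial for this system forces the waves to travel. So the uniform bound limits how fast neighbouring vortex lines separate (§4).
4. Periodicity makes such slow separation impossible for a curl on $\mathbb T^3$ (§5).

The picture behind items 2 and 3 is the focusing of inertial waves; compare [CS]. Item 4 is in the spirit of Polterovich's growth bounds for Hamiltonian maps [Po].

**Notation.** We write $\nabla u=(\partial_ju_i)$, $D=-i\nabla$ and $\omega=\operatorname{curl}u$. The flow of $u$ is $\Phi_t$, and flows are lifted to $\mathbb R^3$ when convenient. The mean over an interval $J$ is $\operatorname{av}_J$. Fix $0<\alpha<\min(1,s-7/2)$, so that $H^s\subset C^{2,\alpha}$.

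## 2. Bounded deformation

Let $\mathcal U_N$ be the set of data such that $\|u(t)\|_{H^s}>N$ for some $t<T^*$. It is open, and the set in the theorem is $\bigcap_{N\in\mathbb N}\mathcal U_N$. By Baire's theorem it suffices to show that each $\mathcal U_N$ is dense.

Suppose that $\mathcal U_N$ misses a ball. We may centre the ball at a smooth field $u_*$. The fields $e_i\cos x_j$ and $e_i\sin x_j$, $i\ne j$, are curls of divergence-free fields and span $\mathbb R^3$ at every point. By parametric transversality, we may therefore assume:

> **(H)** The field $u_*$ is smooth and all zeros of $\omega_*=\operatorname{curl}u_*$ are nondegenerate. Every datum with $\|u_0-u_*\|_{H^s}\le2r$ has a global solution with $\sup_{t\ge0}\|u(t)\|_{H^s}\le N$.

The rest of the paper derives a contradiction from (H). Call a solution *admissible* if its datum is smooth and $\|u_0-u_*\|_{H^s}\le r$.

**Lemma 1.** *There is $A=A(s,N,r)$ such that every admissible solution satisfies $|\nabla\Phi_t|\le A$ and $|(\nabla\Phi_t)^{-1}|\le A$ for all $t\ge0$.*

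*Proof.* We combine Koch's argument with geometric optics [FV, LH]. Recall that if $a,\phi$ are smooth, $\phi$ is real and $\nabla\phi\ne0$ on $\operatorname{supp}a$, then
$$\delta^\sigma\|ae^{i\phi/\delta}\|_{H^\sigma}\to\big\||\nabla\phi|^\sigma a\big\|_{L^2}\qquad(\delta\to0,\ \sigma\in\mathbb R).\tag{2.1}$$

Fix $t_0$, $x_0$, real unit vectors $k_0\perp a_0$, and a real bump function $\chi$ supported near $x_0$ with $\|\chi\|_{L^2}=1$. Write $D_t=\partial_t+u\cdot\nabla$. Near the transported support of $\chi$, put $\phi=k_0\cdot\Phi_t^{-1}$ and $k=\nabla\phi$, so that $D_tk=-(\nabla u)^Tk$. Solve
$$D_ta=(\nabla u)^Ta+ck,\qquad c=|k|^{-2}\,k\cdot(\nabla u-\nabla u^T)a,\qquad a(0)=\chi a_0 .$$
This equation preserves $a\cdot k=0$. Its logarithmic rate of change of area on $k^\perp$ is the trace of $\nabla u$ on that plane, which equals $D_t\log|k|$. So we can choose $a_0$ such that, at $(t_0,\Phi_{t_0}(x_0))$, the solution $\tilde a$ starting from $a_0$ satisfies $|\tilde a|\le|k|^{1/2}$.

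The divergence-free field $Y=\delta\operatorname{curl}(i|k|^{-2}k\times a\,e^{i\phi/\delta})$ equals $(a+\delta a_1)e^{i\phi/\delta}$ with $a_1$ smooth. On $[0,t_0]$ it satisfies
$$D_tY-(\nabla u)^TY=\nabla(-i\delta ce^{i\phi/\delta})+O(\delta).$$

Let $u+v$ be the solution with $v(0)=\frac r2\delta^s\operatorname{Re}Y(0)$. For small $\delta$, (2.1) and (H) give $\|v(t)\|_{H^s}\le2N$. The energy estimate gives $\|v(t)\|_{L^2}=O(\delta^s)$ on $[0,t_0]$. Therefore
$$\frac d{dt}\int v\cdot Y=\int v\cdot\big(D_tY-(\nabla u)^TY+v\cdot\nabla Y\big)=O(\delta^{s+1}+\delta^{2s-1}).$$
It follows that $\delta^s(r/4-o(1))\le2N\|Y(t_0)\|_{H^{-s}}$.

Let $\delta\to0$, and then concentrate $\chi$ at $x_0$. We get $r/(8N)\le|k|^{-s}|\tilde a|\le|k|^{1/2-s}$, where $k=\nabla\Phi_{t_0}(x_0)^{-T}k_0$. This bounds $(\nabla\Phi_{t_0})^{-1}$. Since the determinant is one, it also bounds $\nabla\Phi_{t_0}$. ∎

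**Lemma 2.** *Fix $x\in\mathbb T^3$ and $M\in SL_3(\mathbb R)$. For each $\delta$ take any admissible solution, and define*
$$M_t=\nabla\Phi_t(x)M,\qquad \Gamma_t(Y)=\tfrac12M_t^{-1}\nabla^2u(t,\Phi_t(x))[M_tY,M_tY].$$
*As $\delta\to0$, the coefficients of $T\mapsto\Gamma_{T/\delta}$ tend to zero in the weak-star topology of $L^\infty(0,\infty)$.*

*Proof.* The coefficients are bounded. Let $\bar\Gamma(T)$ be a subsequential limit. With $t=T/\delta$, set
$$Z^\delta_T(Y)=\delta^{-1}M_t^{-1}\big(\Phi_t(x+\delta MY)-\Phi_t(x)\big).$$
These maps of $\mathbb R^3$ fix $0$ and are uniformly bi-Lipschitz. Also $Z_0^\delta=\mathrm{Id}$, and Taylor's formula gives
$$\partial_TZ^\delta=\Gamma_{T/\delta}(Z^\delta)+O(\delta^\alpha|Z^\delta|^{2+\alpha}).$$
By Arzelà–Ascoli, the flow $Z_T$ of $\bar\Gamma(T)$ exists for all $T\ge0$ and is uniformly bi-Lipschitz.

Let $T_0$ be a Lebesgue point of $\bar\Gamma$, and put $Q=\bar\Gamma(T_0)$. The maps $Y\mapsto\varepsilon Z_{T_0+\varepsilon\tau}(Z_{T_0}^{-1}(Y/\varepsilon))$ form the flow of $\bar\Gamma(T_0+\varepsilon\tau)$. Letting $\varepsilon\to0$, we see that the flow $F_\tau$ of the quadratic field $Q$ is uniformly bi-Lipschitz for $\tau\ge0$.

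Differentiate the identity $F_\tau(\lambda Y)=\lambda F_{\lambda\tau}(Y)$ at $\lambda=1$, and use $Q\circ F_\tau=(\nabla F_\tau)Q$. This gives
$$(\nabla F_\tau(Y))^{-1}F_\tau(Y)-Y=-\tau Q(Y).$$
The left side is the dilation observable of [AS]. It is bounded in $\tau$, so $Q=0$. ∎

## 3. Waves along a vortex line

A *segment* is an injective integral curve $\gamma:J\to\mathbb T^3$ of $\omega_*$, where $J=[z_-,z_+]$. A *conormal* along it is a nonzero solution of
$$\xi'=-\nabla\omega_*(\gamma)^T\xi,\qquad \xi\cdot\omega_*(\gamma)=0 .$$
Put $\Lambda(z)=|\xi(z)|$.

On $\mathbb C^2$ we use the Hermitian product $(\cdot,\cdot)$, linear in its first entry. We write $|b|_H^2=(Hb,b)$ and
$$\Sigma=\begin{pmatrix}0&-i\\ i&0\end{pmatrix}.$$

**Proposition 3.** *There are constants $a,C_0$, depending only on $s,N,r$, with the following property. For each segment and conormal there are a constant $C_J$ and a smooth, real, positive definite symmetric $2\times2$ matrix $H(z)$ with $\det H=1$, such that the following holds.*

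*For any $n$ and any $b_0^1,\dots,b_0^n\in C_c^\infty(J^\circ;\mathbb C^2)$, there is a measurable real symmetric matrix $K(T,z)$ with*
$$a^{-1}H\le\Lambda K\le aH,\qquad\|K(T,\cdot)\|_{C^{1,\alpha}(J)}\le C_J,\tag{3.1}$$
*and there are weakly continuous $b^j:[0,\infty)\to L^2(J;\mathbb C^2)$ such that*
$$\partial_Tb^j=\partial_z(\Sigma Kb^j),\qquad b^j(0)=b_0^j,\tag{3.2}$$
$$\sum_j\int_J\Lambda^{2s-1}|b^j(T)|_H^2\,dz\le C_0\sum_j\int_J\Lambda^{2s-1}|b_0^j|_H^2\,dz\qquad(T\ge0).\tag{3.3}$$

The matrix $K$ may depend on the family of data, but it is the same for all $j$. No regularity in $T$ is claimed.

*Proof.* Implicit constants in this proof may depend on the segment and the conormal. They are uniform in time and over admissible solutions.

**Step 1: moving tubes.** Choose $M:J\to SL_3(\mathbb R)$ solving $M'=\nabla\omega_*(\gamma)M$, with $Me_3=\omega_*(\gamma)$ and $M^{-T}e_1=\xi$. It suffices to arrange these conditions at one point. We identify $y,\eta\in\mathbb R^2$ with $(y,0),(\eta,0)\in\mathbb R^3$. A hat denotes the unitary Fourier transform in $y$.

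For an admissible solution whose datum equals $u_*$ near $\gamma(J)$, put
$$\gamma_t=\Phi_t\circ\gamma,\quad M_t=\nabla\Phi_t(\gamma)M,\quad\Psi_t(y,z)=\gamma_t(z)+M_t(z)y,\quad k_t(\eta,z)=M_t(z)^{-T}\eta .$$
Since $\omega(t)\circ\Phi_t=\nabla\Phi_t\,\omega(0)$, we have
$$\begin{aligned}\partial_t\gamma_t&=u(\gamma_t),&\partial_tM_t&=\nabla u(\gamma_t)M_t,\\ \partial_z\gamma_t&=\omega(\gamma_t)=M_te_3,&\partial_zM_t&=\nabla\omega(\gamma_t)M_t.\end{aligned}\tag{3.4}$$
By Lemma 1, $M_t^{\pm1}$ is bounded in $C^{1,\alpha}(J)$, and the curves $\gamma_t$ are uniformly bi-Lipschitz. So for small $\delta$, the map $\Psi_t$ is injective on $\{|y|\le\delta^{1/2}\}\times J$, with Jacobian $1+O(\delta^{1/2})$.

Define $\mathcal R_t:L^2(\mathbb T^3)\to L^2(\mathbb R^2\times J)$, and $\mathcal E_t$ in the opposite direction, by
$$\mathcal R_tg(y,z)=\delta\,g(\Psi_t(\delta y,z)),\qquad(\mathcal E_t\varphi)(\Psi_t(\delta y,z))=\delta^{-1}\varphi(y,z)$$
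for $|y|\le\delta^{-1/2}$, and by zero elsewhere. Both operators have norm at most $1+o(1)$, and $\|\mathcal R_t^*-\mathcal E_t\|\to0$.

For $p\in C_c^\infty(\mathbb R^3)$, let $p(k_t)$ act as a Fourier multiplier in $y$. We claim that, for each $\varphi\in L^2$,
$$\|p(\delta D)\mathcal E_t\varphi-\mathcal E_t\,p(k_t)\varphi\|_{L^2}\to0\quad\text{uniformly in }t.\tag{3.5}$$
By Fourier inversion and density, it suffices to take $p(k)=e^{ik\cdot h}$ and $\varphi\in C_c(\mathbb R^2\times J^\circ)$. In that case (3.5) follows from uniform continuity. Indeed, for bounded $y$ we have $\Psi_t(\delta y,z)+\delta h=\Psi_t(\delta y',z')$, with $y_i'=y_i+(M_t^{-1}h)_i+O(\delta)$ and $z'=z+O(\delta)$.

**Step 2: the perturbation.** Let $\theta\in C_c^\infty((\mathbb R^2\setminus\{0\})\times J^\circ;\mathbb R^3)$, and write $[\theta]=\||k_0|^{s+1}\hat\theta\|_{L^2}$. Suppose first that $[\theta]=r/2$. Take the smooth datum
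$$u_0^\delta=u_*+\delta^{s+1}\operatorname{curl}\mathcal E_0\theta .$$
The operator $\mathcal E_0$ does not depend on the solution, and $\||\delta D|^m\mathcal E_0\theta\|_{L^2}=O(1)$ for every integer $m\geq0$. Hence (3.5) at $t=0$, with $p$ approximating $|k|^{s+1}$, gives
$$\limsup_{\delta\to0}\|u_0^\delta-u_*\|_{H^s}\le[\theta].$$
So the solution $u=u^\delta$ is admissible for small $\delta$, and its datum equals $u_*$ near $\gamma(J)$.

Fix $c>0$ with $c|M_t|\le1/8$ for all $t,z,\delta$. Split $u=U+v$, where $v$ contains the frequencies of length greater than $c/\delta$. Then
$$\|v\|_{L^2}\lesssim\delta^s,\qquad\|\operatorname{curl}v\|_{L^2}\lesssim\delta^{s-1},\qquad\|\operatorname{curl}v\|_{L^\infty}\lesssim\delta^{s-5/2}\le\delta^{1+\alpha}.\tag{3.6}$$
With $t=T/\delta$, define the $L^2$-bounded functions
$$W(T)=\delta^{-s}M_t^{-1}\mathcal R_tv,\qquad B(T)=\delta^{1-s}M_t^{-1}\mathcal R_t\operatorname{curl}v .$$

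Let $\mathcal O=\{|\eta-e_1|<1/2\}$ and $\Omega=\mathcal O\times J^\circ$. A *test function* is a $\varphi(y,z)$ with $\hat\varphi\in C_c^\infty(\Omega)$. This class is stable under differentiation and under multiplication by polynomials in $y$.

Write $F\simeq G$ (or $\hat F\simeq\hat G$) if $\langle F-G,\varphi\rangle\to0$, uniformly in $T$, for every test function. For $L^2$-bounded families the convergence is then uniform for $\hat\varphi$ in compact subsets of $L^2(\Omega)$. For such families, the relation is therefore preserved by bounded equicontinuous families of multipliers on $\bar\Omega$.

All the vectors $k_t(\eta,z)$ with $(\eta,z)\in\Omega$ lie in a fixed annulus. Apply the adjoint of (3.5) to a cutoff equal to one on this annulus, and to that cutoff times the Biot–Savart symbol or $|k|^{s-1}$. We obtain
$$\hat W\simeq\mathcal K_t\hat B,\qquad|k_t|^{s-1}M_t\hat B\simeq\big(\mathcal R_t|D|^{s-1}\operatorname{curl}v\big)^{\wedge},\tag{3.7}$$
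where
$$\mathcal K_tb=M_t^{-1}\frac{ik_t\times M_tb}{|k_t|^2}=\frac{i\,\eta\times M_t^TM_tb}{|k_t|^2}.\tag{3.8}$$
The last function in (3.7) has $L^2$ norm at most $N+o(1)$.

**Step 3: the equation in the tube.** On $\mathbb R^2\times J$, put
$$P=\operatorname{adj}\nabla\Psi,\qquad q=u\circ\Psi-\partial_t\Psi,\qquad\rho=\omega\circ\Psi-\partial_z\Psi,$$
where $\operatorname{adj}$ is the adjugate. By (3.4) and Taylor's formula,
$$q=M_t\Gamma_t(y)+O(|y|^{2+\alpha}),\qquad\rho=O(|y|^{1+\alpha}).\tag{3.9}$$
Here $\Gamma_t$ is the quadratic map of Lemma 2 for the point $\gamma(z)$ and the matrix $M(z)$. Its coefficients are bounded in $C^\alpha(J)$.

The Euler equations say that $\partial_tu+\omega\times u$ is a gradient. By the chain rule, so is
$$\partial_t\big(\nabla\Psi^T\,u\circ\Psi\big)+\nabla\Psi^T\big((\omega\circ\Psi)\times q\big).$$
We use three identities, which do not require $\Psi$ to be invertible:
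$$\operatorname{curl}(\nabla\Psi^Tu\circ\Psi)=P\,\omega\circ\Psi,\qquad\operatorname{div}(P\,u\circ\Psi)=0,\qquad\nabla\Psi^T(\partial_z\Psi\times q)=e_3\times Pq .$$
Taking the curl gives the exact equation
$$\partial_t(P\,\omega\circ\Psi)=\partial_z(Pq)-\operatorname{curl}\big(\nabla\Psi^T(\rho\times q)\big)+e_3\operatorname{div}(P\,\partial_t\Psi).\tag{3.10}$$
Its last term is a polynomial in $y$.

We claim that, with the left sides evaluated at $(T/\delta,\delta y,z)$,
$$\delta^{2-s}P\,\omega\circ\Psi\simeq B,\qquad\delta^{1-s}Pq\simeq W,\qquad\delta^{-s}\nabla\Psi^T(\rho\times q)\simeq B\times\Gamma_t(y).\tag{3.11}$$

After rescaling, $U\circ\Psi$ and $(\operatorname{curl}U)\circ\Psi$ have $y$-spectrum in $\{|\eta|\le1/8\}$. A polynomial in $y$ times at most two such factors pairs to exactly zero with a test function. The region $|y|>\delta^{-1/2}$ is negligible, since test functions decay rapidly and all terms are bounded by powers of $\delta^{-1}(1+|y|)$. Finally, $P-M_t^{-1}$ and $\nabla\Psi-M_t$ are $O(\delta|y|)$. These facts prove the first two relations.

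For the third, write $\tilde v=v\circ\Psi$ and $\tilde w=(\operatorname{curl}v)\circ\Psi$. Then
$$\rho\times q=(\rho-\tilde w)\times(q-\tilde v)+(\rho-\tilde w)\times\tilde v+\tilde w\times q .$$
The first term contributes zero, by its spectrum. By (3.6) and (3.9), the second contributes $O(\delta^\alpha(1+|y|)^2|W|)$ on $|y|\le\delta^{-1/2}$. The third contributes
$$M_t^T\big(M_tB\times M_t\Gamma_t(y)\big)=B\times\Gamma_t(y),$$
up to $O(\delta^\alpha(1+|y|)^3|B|)$. This proves (3.11).

Multiply (3.10) by $\delta^{1-s}$ and rescale. With $\nabla_y=(\partial_1,\partial_2,0)$, every test function satisfies
$$\langle B(T)-B(0),\varphi\rangle=-\int_0^T\Big(\langle W,\partial_z\varphi\rangle+\langle B\times\Gamma_{T'/\delta}(y),\nabla_y\times\varphi\rangle\Big)dT'+o(1),\tag{3.12}$$
locally uniformly in $T$.

**Step 4: the limit $\delta\to0$.** We use an elementary fact about products.

> **(P)** Let $F_m(T)$ be uniformly bounded in $L^2$ of a bounded domain, with $F_m(T)\rightharpoonup F(T)$ for each $T$. Let $h_m(T,\cdot)$ be uniformly bounded and uniformly equicontinuous, with $h_m\to h$ weak-star. Then $h_mF_m\rightharpoonup hF$ in space-time $L^2$ on bounded time intervals.

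To prove (P), replace $h_m(T,\cdot)$ by its means on the cells of a fine partition. The means of $F_m$ on these cells converge strongly in $L^2_{\rm loc}(dT)$, by dominated convergence.

By (3.12) and Arzelà–Ascoli, a subsequence of $\hat B(T)$ converges weakly in $L^2(\Omega)$, for every $T$, to a weakly continuous limit $\beta(T)$. We may also assume that $\mathcal K_{T/\delta}\to\mathcal K$ weak-star. By (P) and Lemma 2, the term containing $\Gamma$ disappears in the limit. Using (3.7), (P), Lemma 1 and $\operatorname{div}(P\,\omega\circ\Psi)=0$, we get
$$\partial_T\beta=\partial_z(\mathcal K\beta),\qquad\eta\cdot\beta=0,\qquad\big\||k_0|^{s-1}M\beta(T)\big\|_{L^2(\Omega)}\le C_1[\theta],\tag{3.13}$$
where $C_1=2A^sN/r$.

The high-frequency part of $u_*$ is smaller than any power of $\delta$. So the first relation in (3.11) gives
$$M\beta(0)=-k_0\times(k_0\times\hat\theta).\tag{3.14}$$
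Multiplying $\theta$ and $\beta$ by a constant removes the normalization $[\theta]=r/2$.

Identify $\mathbb C^2$ with $\operatorname{span}(e_2,e_3)$, and let $g_t$ be the Gram matrix of $M_te_2,M_te_3$. By (3.8), at $\eta=e_1$ the matrix $\mathcal K_t$ acts on $\mathbb C^2$ as $\Sigma g_t/|k_t|^2$.

Put $H=g_0/\Lambda$. Since $Me_2\times Me_3=\xi$, we have $\det H=1$. By Lemma 1, $g_t/|k_t|^2$ satisfies (3.1) with $a=A^4$. These conditions are closed and convex, as is a uniform Lipschitz bound for $\mathcal K_t$ on $\bar\Omega$. They therefore pass to weak-star limits. Thus $\mathcal K(T,e_1,z)$ acts on $\mathbb C^2$ as $\Sigma K$, with $K$ satisfying (3.1).

**Step 5: freezing $\eta$.** Take $L^2$-orthonormal $f_1,\dots,f_n\in C_c^\infty(\mathbb R^2\setminus\{0\})$. Apply the preceding steps to
$$\theta_\varepsilon=2\operatorname{Re}\sum_j\varepsilon f_j(\varepsilon y)e^{iy_1}\Lambda^{-2}Mb_0^j ,$$
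obtaining $\beta^\varepsilon$ and $K^\varepsilon$. The functions $h_j^\varepsilon(\eta)=\varepsilon^{-1}\hat f_j((\eta-e_1)/\varepsilon)$ are orthonormal and concentrate at $e_1$. Since $|Mb|^2=\Lambda|b|_H^2$ on $\mathbb C^2$,
$$[\theta_\varepsilon]^2\to2\sum_j\int_J\Lambda^{2s-1}|b_0^j|_H^2\qquad(\varepsilon\to0).$$

Set $b^{j,\varepsilon}=\int_{\mathcal O}\beta^\varepsilon\,\overline{h_j^\varepsilon}\,d\eta$. A Lipschitz factor inserted in this integral can be replaced by its value at $\eta=e_1$, with an error $O(\varepsilon)$ in $L^2(J)$. So (3.13) and (3.14) show that the first component of $b^{j,\varepsilon}$ tends to zero, that $b^{j,\varepsilon}(0)\to b_0^j$, and that the other two components satisfy
$$\partial_Tb^{j,\varepsilon}=\partial_z\big(\Sigma K^\varepsilon b^{j,\varepsilon}+O_{L^2}(\varepsilon)\big).$$
Let $\varepsilon\to0$ along a subsequence, using Arzelà–Ascoli and (P) again. This gives (3.1) and (3.2). Bessel's inequality and (3.13) give (3.3) with $C_0=2C_1^2$. ∎

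## 4. A rotation virial for the waves

**Proposition 4.** *There is $C_2=C_2(s,N,r)$ such that every segment and conormal satisfy*
$$(\operatorname{av}_J\Lambda^8)^{1/8}\,(\operatorname{av}_J\Lambda^{-2})^{1/2}\le C_2 .$$

The system (3.2) need not conserve energy, because $K$ depends on $T$. It does conserve a rotation density, whose flux is essentially positive on positive frequencies. Counting dimensions will turn this flux into a lower bound for the transmitted energy.

*Proof.* The constants $c,C$ in this proof depend only on $s,a,C_0$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to a frequency $\mu\to\infty$, with everything else fixed.

Since $\det H=1$, we have $\Sigma H\Sigma=H^{-1}$. So $H^{-1}\Sigma$ is self-adjoint for $|\cdot|_H$, with eigenvalues $\pm1$. Consequently
$$|(\Sigma b,b')|\le|b|_H|b'|_H,\qquad|\Sigma Kb|_H\le a\Lambda^{-1}|b|_H,\tag{4.1}$$
and there is a smooth $e:J\to\mathbb C^2$ with $(\Sigma e,e)=|e|_H^2=1$. Put
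$$\ell(z)=\int_{z_-}^z\Lambda,\qquad T_1=2a\ell(z_+),\qquad T_2=3a\ell(z_+).$$

Let $E\subset J^\circ$ be a finite union of compact intervals, with $|E|>0$, on which $\Lambda\le\lambda$. We first prove
$$|E|\int_{z_-}^{\min E}\Lambda^{2s+1}\,dz\le C\,\ell(z_+)^2\lambda^{2s-1}.\tag{4.2}$$

**Step 1: the data.** Fix a real $\phi_0\in C_c^\infty(0,1)$ with $\|\phi_0\|_{L^2}=1$. For large $\mu$, choose $n\ge\mu|E|/2$ disjoint intervals $(x_j,x_j+1/\mu)\subset E$. Put
$$\phi_j(z)=\mu^{1/2}e^{i\mu z}\phi_0(\mu(z-x_j)).$$
Apply Proposition 3 to $b_0^j=\partial_z(\phi_je)$, and set $\zeta^j=\phi_je+\int_0^T\Sigma Kb^j\,dT'$. Then $\partial_z\zeta^j=b^j$. Each $\zeta^j$ is continuous, lies in $H^1$ on bounded time intervals, and solves
$$\Sigma\,\partial_T\zeta=K\,\partial_z\zeta.\tag{4.3}$$

Define $\mathcal F(z)=\frac1n\sum_j\int_0^{T_2}|\partial_T\zeta^j|_H^2\,dT$. By (3.3) and (4.1), for large $\mu$,
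$$\int_J\Lambda^{2s+1}\mathcal F\,dz\le CT_2\lambda^{2s-1}\mu^2.\tag{4.4}$$

By (3.1) there is $C_J'$, independent of $\mu$, with $\pm\partial_zK\le C_J'K$. Call a compact interval $S\subset(z_-,\min E)$ *short* if $e^{C_J'|S|}\le2$ and if $\Lambda$ and $H$ vary by at most a factor $2$ on $S$. We claim that for each short $S$ and all large $\mu$,
$$\mathcal F_S:=\operatorname{av}_S\mathcal F\ge c\,\mu n/T_2.\tag{4.5}$$
Summing (4.5) over finitely many nonoverlapping short intervals and using (4.4) proves (4.2), by exhaustion. Steps 2–5 prove (4.5). Note that $\mathcal F_S=O(\mu^2)$, by (4.4).

**Step 2: choosing a linear combination.** Choose $z_1\in S$ with $\mathcal F(z_1)\le\mathcal F_S$, outside the null set where the formulas defining the $\zeta^j$ fail. On combinations $\zeta=\sum c_j\zeta^j$ impose two sets of linear conditions:

* $\zeta(\cdot,z_1)$ has mean zero on each of $\lfloor n/8\rfloor$ equal subintervals of $[0,T_2]$;
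* $\zeta$ is orthogonal to the first $\lfloor n/4\rfloor$ elements of a fixed orthonormal basis of $L^2([0,T_1]\times J;\mathbb C^2)$.

They define a subspace of $\mathbb C^n$ of dimension at least $n/2$. The trace of a nonnegative Hermitian form does not increase on restriction to a subspace. Averaging over an orthonormal basis of the subspace, we find a unit vector $(c_j)$ in it such that
$$\int_0^{T_2}|\partial_T\zeta(T,z_1)|_H^2\le6\mathcal F_S,\qquad\operatorname{av}_S\int_0^{T_2}|\partial_T\zeta|_H^2\le6\mathcal F_S,\qquad\int_J\int_0^{T_2}|\partial_T\zeta|_H^2=O(\mu^2).\tag{4.6}$$
Poincaré's inequality gives
$$\int_0^{T_2}|\zeta(T,z_1)|_H^2\,dT\le C(T_2/n)^2\mathcal F_S=O(1).\tag{4.7}$$

**Step 3: a sideways energy estimate.** We use the classical device of treating $z$ as the evolution variable. By (4.3),
$$\partial_z(K\zeta,\zeta)=\partial_T(\Sigma\zeta,\zeta)+((\partial_zK)\zeta,\zeta).$$
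Let
$$\mathcal N(z)=\int_0^{T_2-a|\ell(z)-\ell(z_1)|}(K\zeta,\zeta)\,dT .$$
The upper limit is at least $T_1$. Integrate the identity over the corresponding region between $z_1$ and $z$. The contribution of the upper boundary is nonpositive, because $a\Lambda K\ge H\ge\pm\Sigma$. Gronwall's lemma gives
$$\mathcal N(z)\le e^{C_J'|z-z_1|}\Big(\mathcal N(z_1)+\Big|\int_{z_1}^z|\zeta(0,z')|_H^2\,dz'\Big|\Big).$$
Thus $\zeta$ is bounded in $L^2([0,T_1]\times J)$. Since $\zeta(0)=0$ on $S$, (4.7) also gives
$$\int_0^{T_1}|\zeta(T,z)|_H^2\,dT\le C(T_2/n)^2\mathcal F_S\qquad(z\in S).\tag{4.8}$$

The orthogonality conditions now imply $\zeta\rightharpoonup0$ as $\mu\to\infty$. For $\varphi\in C_c^\infty(J^\circ)$, equation (4.3) and an integration by parts show that $\int\zeta\varphi\,dz$ is bounded in $H^1(0,T_1)$. It therefore tends to zero in $L^2(0,T_1)$. Approximation by finite-rank kernels gives the following.

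> **(C)** Suppose the kernels $h_\mu(T,z,z')$ are uniformly $O(|z-z'|^{\alpha-1})$, and are equicontinuous in $(z,z')$ away from the diagonal. Then $\int_Jh_\mu\,\zeta(T,z')\,dz'\to0$ in $L^2_{T,z}$, for $0\le T\le T_1$.

**Step 4: positive frequencies.** Fix $\max E<z_2<z_3<z_+$, and let $J'=[\min S,z_3]$. Take $\kappa\in C_c^\infty(J^\circ)$ equal to one near $J'$.

Let $\Pi$ be the projection onto positive $z$-frequencies on $\mathbb R$. Off the diagonal, its kernel is $i/(2\pi(z-z'))$. Put $Z=\Pi(\kappa\zeta)$. In $L^2([0,T_1]\times\mathbb R)$ we have $Z=O(1)$ and $\nabla_{T,z}Z=O(\mu)$.

On $J'$,
$$\Sigma\,\partial_TZ=K\,\partial_zZ+f,\qquad f=[\Pi,K]\partial_z(\kappa\zeta)-\Pi(\kappa'K\zeta).$$
After integration by parts, the commutator term has kernel a constant times
$$\kappa(z')\,\partial_{z'}\frac{K(T,z')-K(T,z)}{z-z'} .$$
By (3.1), this kernel satisfies the assumptions of (C). So does the kernel of the other term. Hence $f\to0$ in $L^2([0,T_1]\times J')$.

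Let $S'$ be the middle third of $S$. Take $\kappa_1\in C_c^\infty(S^\circ)$ with $0\le\kappa_1\le1$, equal to one near $S'$. By (C), both $\Pi((\kappa-\kappa_1)\zeta)$ and its time derivative tend to zero in $L^2([0,T_1]\times S')$. For the time derivative, use (4.3) and integrate by parts.

The projection $\Pi$ is a contraction for the constant matrix $H(z_1)$. So (4.6) and (4.8) imply
$$\frac1{|S|}\int_0^{T_1}\!\!\int_{S'}|\partial_TZ|_H|Z|_H\le C\frac{T_2}n\mathcal F_S+o(\mu).\tag{4.9}$$

**Step 5: the virial identity.** Define
$$\mathsf n=\operatorname{Im}(\Sigma\,\partial_zZ,Z),\qquad\mathsf j=\operatorname{Im}(\Sigma\,\partial_TZ,Z).$$
Since $K$ is Hermitian, on $J'$ we have, in distributions,
$$\partial_T\mathsf n-\partial_z\mathsf j=-2\operatorname{Im}(\Sigma\,\partial_TZ,\partial_zZ)=-2\operatorname{Im}(f,\partial_zZ).$$
The right side is $o(\mu)$ in $L^1$.

We test this identity against $\chi=\chi_1(z)^2\chi_2(T+2a\ell(z))$, where:

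* $\chi_1$ increases smoothly from $0$ to $1$ across $S'$, with $|\chi_1'|\le C/|S|$;
* $\chi_2$ decreases from $1$ to $0$ across $[2a\ell(z_2),2a\ell(z_3)]$, with $\chi_2'=-\psi^2$ and $\psi$ smooth.

For $T\ge0$, the function $\chi$ is supported in $[0,T_1)\times J'$. Approximating $Z$ in $H^1$ justifies the computation, and we obtain
$$\iint(\chi_1^2)'\chi_2\,\mathsf j=\int\chi\,\mathsf n\big|_{T=0}\,dz+\iint\chi_1^2\psi^2(2a\Lambda\mathsf j-\mathsf n)+o(\mu).\tag{4.10}$$

*The last integral is bounded below.* We have $2a\Lambda K-\Sigma\ge H$. So $R=\chi_1\psi\,(2a\Lambda K-\Sigma)^{1/2}$, extended by zero, is bounded and Lipschitz in $z$, uniformly in $T$ and $\mu$. Since $\partial_zZ=i|D_z|Z$, the integral equals
$$\operatorname{Re}\iint(R|D_z|Z,RZ)+o(1)=\iint(|D_z|RZ,RZ)+O(1)\ge-O(1).$$
Here we used Calderón's commutator estimate $\|[R,|D_z|]\|_{L^2\to L^2}\le C\|\partial_zR\|_{L^\infty}$ [Ca].

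*The initial term is at least $\mu-O(1)$.* Write $\zeta(0)=\phi e$ with $\phi=\sum c_j\phi_j$. The supports of the $\phi_j$ are disjoint, so $\|\phi\|_{L^2}=1$ and $\operatorname{Im}\int\phi'\bar\phi=\mu$.

The commutator $[\Pi,e]$ has a smooth kernel, so $Z(0)-e\Pi\phi$ is bounded in $H^1(J')$. Also $\chi(0,\cdot)=1$ near $E$, and $\Pi\phi$ is bounded in $H^1$ away from $E$. Integrating the cross term by parts, we find
$$\int\chi\,\mathsf n\big|_{T=0}=\operatorname{Im}\int_{\mathbb R}(\Pi\phi)'\,\overline{\Pi\phi}+O(1)\ge\operatorname{Im}\int\phi'\bar\phi-O(1)=\mu-O(1).$$

By (4.1) and (4.9), the left side of (4.10) is at most $C(T_2/n)\mathcal F_S+o(\mu)$. This proves (4.5), and hence (4.2).

**Step 6: conclusion.** Reflection in $z$ combined with complex conjugation preserves the form of (3.1)–(3.3). So (4.2) also holds with the integral taken over $[\max E,z_+]$.

Split $\{\Lambda<\lambda\}$ at a median point, and exhaust each half by sets $E$. Apply (4.2) to the right half and its mirror image to the left half, and add. With $m(\lambda)=|\{\Lambda<\lambda\}|/|J|$ and $\bar\Lambda=\operatorname{av}_J\Lambda$, this gives
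$$m(\lambda)\operatorname{av}_J\Lambda^{2s+1}\le C\bar\Lambda^2\lambda^{2s-1}.$$
Since $m(2\bar\Lambda)\ge1/2$, we get $\operatorname{av}_J\Lambda^{2s+1}\le C\bar\Lambda^{2s+1}$. By Jensen's inequality we also get $m(\lambda)\le C(\lambda/\bar\Lambda)^{2s-1}$, and therefore $\operatorname{av}_J\Lambda^{-2}\le C\bar\Lambda^{-2}$. As $2s+1>8$, the proposition follows. ∎

## 5. Vortex lines on the torus

Let $X_z$ be the flow of $\omega_*$. Constants may now depend on $\omega_*$.

### 5.1. The vorticity has no zeros

The conormals along a segment, together with zero, form a two-dimensional space. Choose a basis $\xi_1,\xi_2$ that is orthonormal for $\operatorname{av}_J(\xi\cdot\tilde\xi)$. By Proposition 4 and Jensen's inequality, every unit combination satisfies
$$\operatorname{av}_J\Lambda^8\le C_2^8,\qquad\operatorname{av}_J\Lambda^{-2}\le C_2^2 .$$
We use the identity
$$\frac1{2\pi}\int_0^{2\pi}|\xi_1\cos\vartheta+\xi_2\sin\vartheta|^{-2}\,d\vartheta=|\xi_1\times\xi_2|^{-1}.$$
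Together with Cauchy–Schwarz, it gives
$$\operatorname{av}_J|\xi_1\times\xi_2|^{-1}\le C_2^2,\qquad\operatorname{av}_J|\xi_1\times\xi_2|\le1.\tag{5.1}$$
Since $X_z$ preserves volume, $\xi_1\times\xi_2$ is a constant multiple of $\omega_*(\gamma)$. Hence
$$\operatorname{av}_J|\omega_*(\gamma)|\cdot\operatorname{av}_J|\omega_*(\gamma)|^{-1}\le C_2^2.\tag{5.2}$$

At a zero of $\omega_*$, the matrix $\nabla\omega_*$ would be invertible and trace-free. It would thus have an eigenvalue with negative real part. By the stable manifold theorem, some nonconstant orbit would converge exponentially to the zero. On that orbit (5.2) fails for $J=[0,L]$ with $L$ large. So $\omega_*$ vanishes nowhere.

### 5.2. Vortex lines separate slowly

Let $G(x,z)$ be the norm of $\nabla X_z(x)$ followed by orthogonal projection onto $\omega_*(X_zx)^\perp$. This is the norm of the map induced on vectors modulo $\omega_*$. In particular, $G(x,z+z')\le G(x,z)\,G(X_zx,z')$.

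On a segment, put $w=|\xi_1|+|\xi_2|$, so that $\operatorname{av}_Jw^8\le C$. Since $|\omega_*|$ is bounded above and below, (5.1) gives $|\xi_1\times\xi_2|\ge c$ on all of $J$. The pairing of $\xi_i$ with a vector transported by $X_z$ is constant. By Cramer's rule,
$$G(\gamma(z),z'-z)\le Cw(z)w(z').$$
Let $p(x)\in(0,\infty]$ be the least period of $x$. It follows that
$$F(x,L):=\frac1{L^2}\int_0^L\!\!\int_0^LG(X_zx,z'-z)^8\,dz\,dz'\le C_3$$
for $L<p(x)$. By continuity, this also holds for $L=p(x)<\infty$.

We claim that $F\le4C_3$ for all $x$ and $L$. Otherwise, for some $L$, the open set $V=\{F(\cdot,L)>4C_3\}$ is nonempty, and $p<L$ on $V$. Pick $x\in V$ with $p(x)>\frac23\sup_Vp$, and take a small transversal disc through $x$.

Points of the disc near $x$ return to it exactly once in the time interval $(0,\frac32p(x)]$. Their periods lie in this interval, so the return map is the identity near $x$. The integrand of $F(x,L)$ is then $p(x)$-periodic in both variables. Hence $F(x,L)\le4F(x,p(x))\le4C_3$, a contradiction.

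Now restrict the double integral to $[0,1]\times[L-1,L]$ and use submultiplicativity. Separately, integrate $F(x,2L)$ in $x$ and use preservation of volume. These two operations give, for all $L>0$,
$$G(x,L)\le C(1+L)^{1/4},\qquad\int_{\mathbb T^3}\frac1L\int_0^LG(x,z)^8\,dz\,dx\le C.\tag{5.3}$$

### 5.3. The obstruction from periodicity

A curl has mean zero. So the following lemma contradicts (H) and completes the proof of the theorem.

**Lemma 5.** *No smooth, nowhere vanishing, divergence-free field $\omega_*$ of mean zero on $\mathbb T^3$ satisfies (5.3).*

*Proof.* Assume (5.3), and lift the flow to $\mathbb R^3$. For $h\in\mathbb R^3$, decompose orthogonally
$$\nabla X_z(x)h=h^\perp(z)+(\sigma(x,z)\cdot h)\,\omega_*(X_zx),\qquad|h^\perp(z)|\le G(x,z)|h| .$$
The one-form $|\omega_*|^{-2}\omega_*\cdot dx$ takes the value one on $\omega_*$, so its Lie derivative along $\omega_*$ annihilates $\omega_*$. Since $\sigma$ is the pull-back of this form by $X_z$,
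$$|\partial_z\sigma(x,z)|\le CG(x,z).\tag{5.4}$$

**Step 1: a bound on displacements.** We show that, for large $L$,
$$|X_zx-x|\le CL^{3/10}\qquad(0\le z\le L,\ x\in\mathbb R^3).\tag{5.5}$$

Let $\mathfrak m(x)=\sup_{0<\tau\le L^2}\tau^{-1}\int_0^\tau G(x,z)\,dz$. Up to constants, the supremum can be restricted to $O(\log L)$ dyadic values of $\tau$. So (5.3) gives $\|\mathfrak m\|_{L^8}\le C(\log L)^{1/8}$.

Let $x,x'\in[0,2\pi]^3$. Average the integral of $\mathfrak m$ along the broken line from $x$ to $x''$ to $x'$, over $x''\in[0,2\pi]^3$. The average is at most
$$C\int_{[0,2\pi]^3}\mathfrak m(y)\big(|y-x|^{-2}+|y-x'|^{-2}\big)\,dy\le C\|\mathfrak m\|_{L^8}.$$
So there is a path $c$ from $x$ to $x'$, of bounded length and parametrized by arclength, with $\int_c\mathfrak m\le C(\log L)^{1/8}$.

Given $\tau_0\in(0,L]$, solve along this path
$$\tau'=-\big(\sigma(c,\tau)-\sigma(c,0)\big)\cdot c',\qquad\tau(0)=\tau_0 .$$
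By (5.4), $|\tau'|\le C\mathfrak m(c)\tau$ as long as $0<\tau\le L^2$. For large $L$, Gronwall's lemma gives $0<\tau\le L^{6/5}$ along the whole path.

The derivative of $X_\tau(c)$ along the path is $(c')^\perp(\tau)+(\sigma(c,0)\cdot c')\,\omega_*$. By (5.3), it is $O(L^{3/10})$. So the final value $\tau_1\in(0,L^{6/5}]$ satisfies
$$\big|(X_{\tau_1}x'-x')-(X_{\tau_0}x-x)\big|\le C_4L^{3/10}.$$
Displacements are periodic, so such a $\tau_1$ exists for all $x,x'\in\mathbb R^3$.

Suppose that some displacement $d=X_{\tau_0}x-x$ had $|d|\ge2C_4L^{3/10}$. Then every point would advance at least $|d|/2$ in the direction of $d$ at some time in $(0,L^{6/5}]$. Iterating, and using that the speed is bounded, we would get $d\cdot(X_zx'-x')\to+\infty$ as $z\to\infty$, uniformly in $x'$. But
$$\int_{\mathbb T^3}(X_zx'-x')\,dx'=z\int_{\mathbb T^3}\omega_*=0 .$$
This proves (5.5).

**Step 2: a degree argument.** Define $\mathcal P(x)=L^{-1}\int_0^LX_zx\,dz$. Since $\mathcal P-\mathrm{Id}$ is periodic, $\mathcal P$ induces a map of degree one on the torus. Thus
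$$\int_{\mathbb T^3}\det\nabla\mathcal P=(2\pi)^3 .$$

By (5.5),
$$\nabla\mathcal P\,\omega_*=L^{-1}(X_L-\mathrm{Id})=O(L^{-7/10}).$$
For a general vector $h$, write $\omega_*(X_zx)=\partial_z(X_zx-X_Lx)$ and integrate by parts:
$$L\,\nabla\mathcal P\,h=\int_0^Lh^\perp\,dz+(\sigma(x,0)\cdot h)(X_Lx-x)-\int_0^L(\partial_z\sigma\cdot h)(X_zx-X_Lx)\,dz .$$
With $\bar G=L^{-1}\int_0^LG\,dz$, (5.4) and (5.5) give $|\nabla\mathcal P|\le CL^{3/10}(1+\bar G)$. Therefore
$$|\det\nabla\mathcal P|\le\frac{|\nabla\mathcal P\,\omega_*|}{|\omega_*|}\,|\nabla\mathcal P|^2\le CL^{-1/10}(1+\bar G)^2 .$$
By (5.3), the integral of the right side tends to zero as $L\to\infty$. This contradicts the degree formula. ∎

Hence (H) is impossible. Every $\mathcal U_N$ is open and dense, and the theorem follows. ∎
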